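\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{thmp}{Theorem (Paulin)}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cor}{Corollary}
\newtheorem*{ques}{Question}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\f}{\mathbb{F}}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\qb}{\bar{\mathbb{Q}}_p}
\newcommand{\cp}{\mathbb{C}_p}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\e}{\mathcal{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\hot}{\hat{\otimes}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dep}{depth}
\newcommand{\Fr}{\mathrm{Frob}}
\begin{document}

\title{A Picard Theorem for the Eigencurve}
\author{Claude}
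\date{Autonomous unpublished manuscript}
\begin{abstract}
Local to global compatibility at a prime $l\neq p$ holds on the $p$-adic eigencurve outside a discrete set. We prove that this set is infinite, for every odd $p$ and every $l$. This follows from a Picard theorem: a Hecke operator away from $p$ which is invariant under twisting, topologically nilpotent and prime to $p$ takes every value in the open unit disc infinitely often. In particular the infinite fern is Zariski dense in every curve of an unobstructed deformation space with fixed determinant. We also show that a non-ordinary component of the eigencurve has infinitely many points above every point of its weight disc. The tame level and the residual representation are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $p$ be an odd prime, let $N$ be prime to $p$, and let $\e$ be the reduced cuspidal eigencurve of tame level $N$. A point $x\in\e(\qb)$ carries a semisimple 2-dimensional representation $V_x$ of $G_\q$, and hence a Weil-Deligne representation $(\rho_{x,l},N_x)$ at each prime $l\neq p$. An eigenform belonging to $x$ also generates a smooth representation $\pi_{x,l}$ of $GL_2(\q_l)$. Write $\pi$ for the local Langlands correspondence. The two objects are compared in \cite{Pau1}:

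\begin{thmp}
Outside a discrete set of points, $\pi(\rho_{x,l},N_x)\cong\pi_{x,l}$. If $V_x$ is irreducible, an exception requires $\pi(\rho_{x,l},N_x)$ to be one dimensional.
\end{thmp}

Call $x$ a \textit{failure point at $l$} if $V_x$ is irreducible and $\pi(\rho_{x,l},N_x)$ is one dimensional. Compatibility does fail at such a point, because $q$-expansions show that $\pi_{x,l}$ has infinite dimension. Under mild hypotheses Paulin (\cite{Pau2}) and Newton (\cite{New1}, \cite{New2}) proved that, once $l$ is allowed in the level, failure points are crossings of special and principal series components. These theorems describe the eigencurve near a given failure point. They leave open the global problem:

\begin{ques}
Are there failure points at every $l$? Are there infinitely many?
\end{ques}

For $l\nmid Np$ this asks for the zeros of the bounded function $T_l^2-(l+1)^2S_l$. On an ordinary component one counts them by Weierstrass preparation. The rest of the eigencurve has infinite degree over weight space, and there a function can be non-constant and topologically nilpotent without vanishing anywhere. The eigenvalue of $U_p$ is such a function. We prove that Hecke operators away from $p$ behave quite differently.

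Let $G$ be the Galois group of the maximal extension of $\q$ unramified outside $Np\infty$. Let $E/\qp$ be finite, with integers $\oo$ and residue field $\f$, and let $\bar V$ be any semisimple 2-dimensional representation of $G$ over $\f$. Let $\vartheta$ be the Teichm\"uller lift of $\det\bar V$, and let $R^0$ be the universal pseudodeformation ring of $\bar V$ with determinant $\vartheta$. If $V_x$ lifts $\bar V$, then
$$V_x^0=V_x\otimes(\vartheta/\det V_x)^{1/2}$$
defines a point of $\Spec R^0$. These points form the infinite fern, and elements of $R^0$ act as Hecke operators which are invariant under twisting. We call an irreducible component $\Spec R$ of $\Spec R^0$ \textit{modular} if some non-ordinary component of $\e$ maps into it, and we write $\e_R$ for the union of all the non-ordinary components which do. The domain $R$ then has dimension 3. Our main theorem is:

\begin{thma}
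Let $\Spec R$ be a modular component. Let $f$ be an element of the maximal ideal of $R$ which is prime to $p$, meaning that $\dim R/(p,f)=1$. Then for every $c\in\cp$ with $|c|<1$ there are infinitely many $x\in\e_R(\cp)$ with $f(x)=c$.
\end{thma}

Gouv\^ea and Mazur (\cite{GM}) showed that the fern is Zariski dense in an unobstructed deformation space. Theorem A gives the following sharpening.

\begin{cor}
If $\Spec R$ is modular and $R$ is factorial, for instance $R\cong\oo[[X,Y]]$, then every irreducible curve in $\Spec R[1/p]$ contains infinitely many of the points $V^0_x$.
\end{cor}

It also answers the question. Say that $l\nmid Np$ is a \textit{level raising prime} for $\bar V$ if the eigenvalues of $\Fr_l$ on $\bar V$ have ratio $l^{\pm1}$.

\begin{thmb}
\begin{enumerate}
\item For every prime $l\neq p$, the eigencurve of tame level $1$, and hence that of any tame level, has infinitely many failure points at $l$.
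\item Let $\Spec R$ be any modular component. For all level raising primes $l$ outside a set of density zero, $\e_R$ has infinitely many failure points at $l$.
\end{enumerate}
\end{thmb}

The method applies equally to the weight map. Coleman and Mazur (\cite{CM}) showed that a component of $\e$ omits at most finitely many points of its weight disc. Diao and Liu (\cite{DL}) proved the valuative criterion of properness, and Hattori and Newton (\cite{HN}) showed that components of finite degree are finite.

\begin{thmc}
Every non-ordinary irreducible component of $\e$ has infinitely many points above every $\cp$-point of its weight disc.
\end{thmc}

When $p\geq11$ and $\bar V$ is irreducible, and is reducible and very generic at $p$, Theorem C also follows from the proof of the ghost conjecture in \cite{LTXZ}. We do not use the ghost conjecture.

Here is the idea of the proof. Let $s$ be the slope, viewed as a function on the Berkovich eigencurve. If $f$ has no zeros then $v(f)$ is a positive harmonic function. The halo theorem and the Atkin-Lehner symmetry keep it bounded near the boundary of weight space. It has a definite flux through each of the infinitely many boundary annuli, so it must be unbounded over the centre. We prove a Phragm\'en-Lindel\"of principle which then produces a path along which $s$ and $v(f)/s$ both tend to infinity. Such a path runs extremely close to the curve $f=0$ in deformation space. On the other hand we show that all powers $U_p^{\pm i}$ are well approximated by meromorphic functions on deformation space, whose poles do not become worse as $i$ grows. The maximum principle on the curve $f=0$ now forces $s$ to be almost constant along the path, which is absurd.

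Several ingredients have a history. Recovering a crystalline period from its de Rham truncations is the method of Kisin (\cite{Kis}) and Liu (\cite{Liu}), and dividing a period by its order of vanishing is used in \cite{DL}. Section 3 is a quantitative form of these arguments. The use of twin points goes back to \cite{GM}, and Newton and Thorne (\cite{NT2}) use them to pass between boundary annuli. The path is constructed as in Iversen's theorem on asymptotic values.

We should say what is not proved. Theorem A concerns $\e_R$ and not each of its components, and it gives no asymptotic count. We cannot show that the exceptional set in Theorem B(2) is empty. We exclude $p=2$.

\subsection*{Arrangement of the Paper}
In \S2 we collect what we need from potential theory. In \S3 we estimate crystalline periods in families. In \S4.1 we prove the Phragm\'en-Lindel\"of principle, and in \S4.2 we rule out the paths described above. In \S5 we recall the relevant theorems about the eigencurve and deduce Theorems A, B and C.

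\section{Subharmonic Functions on Curves}
\noindent
We normalise $v(p)=1$ and $|\cdot|=p^{-v}$, and we write $u^+=\max(u,0)$. Unless a field is specified, a \textit{point} of a rigid space means a point of the associated Berkovich space over $\cp$. In estimates, $C$ and $c$ are positive constants which may change from line to line.

Let $Z$ be a smooth curve without boundary. We use the following standard facts (\cite{Thu}, chapter 3).

\begin{prop}\label{pot}
\begin{enumerate}
\item If $F$ is analytic and vanishes on no component, then $-v(F)$ is subharmonic, and it is harmonic away from the zeros of $F$. Sums, positive multiples and maxima of subharmonic functions are subharmonic. A subharmonic function which attains its maximum on a connected curve is constant.
\item If $g\geq0$ is continuous and subharmonic and $\Omega$ is a connected component of $\{g>0\}$, then $g\cdot1_\Omega$ is subharmonic.
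\item A continuous piecewise affine function $u$ has a Laplacian $\mu_u$. This is a locally finite discrete measure, whose mass at a point is minus the sum of the outgoing slopes. It is non-negative if and only if $u$ is superharmonic. If the supports of $u$ and $u'$ have compact intersection then
$$\int u\,d\mu_{u'}=\int u'\,d\mu_u.$$
\end{enumerate}
\end{prop}

The \textit{depth} of a point $\zeta$ of the affine line with coordinate $T$ is $\sup_{c\in\cp}v(T-c)(\zeta)$. The depth of a closed disc is that of its Gauss point, so a disc of radius $p^{-t}$ has depth $t$.

\begin{lem}\label{count}
Let $z$ lie in a valued extension of $\qp$ and let $t\geq0$. Let $m$ run over a subset of $\{0,\dots,j-1\}$, from which one index with $v(z-m)$ maximal has been removed. Then $\sum_m(v(z-m)-t)^+\leq jp^{-t}$.
\end{lem}
\begin{proof}
For $u\geq0$ at most $jp^{-u}$ of the remaining indices have $v(z-m)\geq u$. Integrate over $u\geq t$.
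\end{proof}

\section{Crystalline Periods in Families}

\subsection{Period Rings}
For $r>0$ put $\|\sum[x_n]p^n\|_r=\max p^{-n}|x_n|^r$ on $W(\oo_{\cp^\flat})[1/p,1/[p^\flat]]$. For a compact interval $J\subset(0,\infty)$ let $B_J$ be the completion for $\|\cdot\|_J=\max_{r\in J}\|\cdot\|_r$, and let $B=\varprojlim B_J$ (see \cite{FF}). Each $\|\cdot\|_r$ is multiplicative, $\log\|y\|_r$ is convex in $r$, and $\|\varphi y\|_r=\|y\|_{pr}$.

Fix $n\geq1$ and put $r_*=p^{-n}$. Let $q$ be the $p^n$-th cyclotomic polynomial evaluated at Fontaine's element $[\varepsilon]$. Then $\|q\|_r=\max(p^{-1},p^{-r/r_*})$. For $r_*\in J$ the ring $B_J/q^j$ does not depend on $J$, and $B_J/q=\cp$. We call this ring $B/q^j$ and write $\|\cdot\|_J$ for its quotient norm.

\begin{lem}\label{two}
\begin{enumerate}
\item Suppose that $r_*$ and $J'$ lie in the interior of $J$. There is $c>0$ such that $\|y\|_{J'}\leq p^{-cj}\|y\|_J$ for all $j$ and all $y\in q^jB_J$.
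\item If $J$ and $J'$ both contain $r_*$, there is $C$ such that $\|\cdot\|_{J'}\leq p^{Cj}\|\cdot\|_J$ on $B/q^j$ for all $j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The graph of $\log\|y/q^j\|_r$ lies on or below its chord over $J$. On $J'$ the graph of $\log\|q\|_r$ lies a definite distance below its chord over $J$.

(2) Choose a continuous $\z_p$-linear section $\varsigma:\oo_{\cp}\to W(\oo_{\cp^\flat})$ of reduction modulo $q$. Repeated division by $q$ gives $y\equiv\sum_{m<j}\varsigma(y_m)q^m$ with $|y_m|\leq C^{m+1}\|y\|_J$. Now estimate the right hand side on $J'$.
\end{proof}

Taking coordinates, the lemma extends to tensor products with $\qb$ or with an affinoid algebra.

\subsection{Families of $(\varphi,\Gamma)$-modules}
The cyclotomic character has Sen weight $1$. Let $Y$ be a connected smooth rigid curve over $E$. We say that $Y$ satisfies $(\dagger)$ if we are given:
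\begin{enumerate}
\item a normal affinoid domain $A$ of dimension at most $2$ and a morphism $Y\to X=\mathrm{Sp}\,A$ with $A\to\oo(Y)$ injective;
\item a continuous 2-dimensional pseudorepresentation of $G$ over $A$ which is absolutely irreducible over $\Frac A$;
\item a non-constant $\kappa\in A$ and a unit $a\in\oo(Y)$ with $|a|\leq1$, such that for all $x\in Y(\qb)$ the representation $V_x$ has Sen weights $0,-\kappa(x)$ and $D_{cris}(V_x)^{\varphi=a(x)}\neq0$.
\end{enumerate}
We assume $(\dagger)$ for the rest of this section, and put
$$s=v(a),\qquad\sigma=s+1.$$
Note that $a$ need not lie in $A$. We embed $X$ in a unit polydisc and measure distances $\|x-x'\|$ there. With the quotient norm on $A$ we have $|F(x)-F(x')|\leq\|F\|\,\|x-x'\|$.

Let $\mathcal{M}$ be the $A$-span of the image of $G$ in $M_2(\overline{\Frac A})$. The trace pairing embeds it in $A^4$, so it is a finite $A$-module on which $G$ acts continuously by left multiplication. Choose a Noether normalisation $A_0\subset A$ and let $M$ be the double $A_0$-dual of $\mathcal{M}$. Since $A_0$ is regular of dimension at most 2, $M$ is projective over $A_0$. We norm it as a direct summand of a free $A_0$-module.

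Take $n$ large, let $K_n=\qp(\mu_{p^n})$, and put
$$d=[K_n:\qp]\,\mathrm{rank}_{A_0}M,\qquad J_0=[p^{-d-1}r_*,\,pr_*].$$
Let $\mathcal{R}\subset B_{J_0}$ be the ring of functions on the corresponding closed annulus in the variable $[\varepsilon]-1$. The inclusion is isometric. By \cite{BC} and \cite{KL} (see also \cite{KPX}, \S2.2), the restriction of $M$ to $G_{\qp}$ has a $(\varphi,\Gamma)$-module, whose sections over this annulus form a finite projective $A_0\hot\mathcal{R}$-module $D$ with
$$D\otimes_{A_0\hot\mathcal{R}}(A_0\hot B_{J_0})=M\hot B_{J_0}.$$
It is functorial, so $A$ acts on it, and it commutes with base change in $A_0$. The Lie algebra of $\Gamma$ acts through a bounded $A$-linear operator $\nabla$. The module $D/qD$ is projective of rank $d$ over $A_0$ and $\nabla$ induces the Sen operator $\Theta$ on it. On $q^mD/q^{m+1}D$ it induces $\Theta+m$.

There is a dense Zariski open subset of $X$ on which $A$ is \'etale over $A_0$ and $M=\mathcal{M}$ is an Azumaya algebra. Call $x\in Y(\qb)$ \textit{generic} if it maps into this subset and $\kappa(x)\notin\z$. Generic points are dense in $Y$ and Zariski dense in $X$. At such a point $M\otimes_{A,x}\qb\cong V_x^{\oplus2}$ is a direct summand of $M\otimes_{A_0,x}\qb$. In particular
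\begin{equation}\label{sen}
\Theta(\Theta+\kappa)=0.
\end{equation}

For generic $x$ choose a non-zero $y_x\in D_{cris}(V_x)^{\varphi=a(x)}$. By \cite{Ber} it is a $\Gamma$-invariant element of $D_{rig}^\dagger(V_x)[1/t]$. No Sen weight is a non-zero integer, so $y_x$ has neither zeros nor poles at the zeros of $t$. The equation $y_x=a(x)\psi(y_x)$ shows that it is defined on our annulus. As $\varphi$ is bijective on the perfect rings, it also lies in $V_x\otimes B$. Finally $\nabla$ is injective on the graded pieces with $m\geq1$. So the kernel of $\nabla$ modulo $q^j$ on the $(\varphi,\Gamma)$-module of $V_x$ is $(K_n\otimes\qb)\,y_x$.

\subsection{Approximating the Frobenius Eigenvalue}
Given an integer $j_0$, put, for $j\geq j_0$,
$$P_j=\prod_{j_0\leq m<j}(\kappa-m),\qquad\delta_j=\max\Big(0,\max_{j_0\leq m<j}v(\kappa-m)\Big).$$
By Lemma \ref{count}, $v(P_j)\leq j+\delta_j$.

\begin{prop}\label{approx}
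Let $\p\subset A$ be a prime of height at most one. There exist $j_0\geq1$ and $b\in A\setminus\p$, with $\|b\|\leq1$ and $\kappa-m\notin\p$ for all $m\geq j_0$, having the following property. For every $i\in\z$ there are constants $c,C>0$ and elements $F_{i,j}\in A$, for $j\geq j_0$, such that $\|F_{i,j}\|\leq p^{Cj}$ and
\begin{equation}\label{key}
v\Big(\frac{F_{i,j}}{P_j}-a^ib\Big)\geq cj-C\sigma-\delta_j
\end{equation}
at all points of $Y$ where $P_j\neq0$.
\end{prop}
It is essential that $b$ and $P_j$ do not depend on $i$.
\begin{proof}
We first construct truncated periods over $A$. Put
$$Q_j(T)=\prod_{m=1}^{j-1}(1-T/m)\prod_{m=0}^{j-1}(T+\kappa-m).$$
By (\ref{sen}), $\nabla Q_j(\nabla)$ kills $D/q^j$. Also $\|Q_j(\nabla)\|\leq p^{Cj}$. For $e\in D$ and $\lambda\in\mathrm{Hom}_A(M,A)$ define
$$y_j=\lambda\Big(\sum_\gamma\gamma\,Q_j(\nabla)e\Big)\in A\hot B/q^j,$$
where $\gamma$ runs over lifts to $\Gamma$ of the elements of $\mathrm{Gal}(K_n/\qp)$. Then $y_{j+1}\equiv(\kappa-j)y_j$ modulo $q^j$. By Lemma \ref{two}(2), for every $J\ni r_*$ we have $\|y_j\|_J\leq p^{C_Jj}$. At a generic point the operator $\sum\gamma Q_j(\nabla)$ has image $(\qb y_x)^{\oplus2}$ modulo $q^j$. We may therefore choose $e$ and $\lambda$ with $y_1\neq0$. All the $y_j$ are then non-zero.

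Suppose that $\p$ has height one. Let $n_j$ be the least value of $\ord_\p\beta(y_j)$ as $\beta$ runs over the continuous linear forms $B/q^j\to\qp$. At most one of the elements $\kappa-m$ lies in $\p$, and beyond it $n_{j+1}\leq n_j$. Choose $j_0$ beyond it such that $n_j=n_{j_0}$ for $j\geq j_0$. As $A$ is normal, some $u\in\Frac A$ has order $-n_{j_0}$ at $\p$ and no other poles. Multiplication by $u$ is a bounded map from the symbolic power $\p^{(n_{j_0})}$ to $A$. Replace $y_j$ by $uy_j$ for $j\geq j_0$, and no longer count the poles of $u$ as generic points. If $\p=0$, take $j_0=1$ and change nothing.

In either case there is a continuous linear form $\beta$ on $B/q^{j_0}$ such that $b=\beta(y_{j_0})\notin\p$ and $\|b\|\leq1$. For each generic $x$ there is $y\in\qb\otimes B$ with
$$\varphi y=a(x)y,\qquad y_j(x)\equiv P_j(x)\,y\pmod{q^j}\quad(j\geq j_0).$$

Now fix $i$ and choose $J$ with $r_*$ and $p^ir_*$ in its interior. Since $\qp$ is discretely valued, $B_J\to B/q^j$ has a linear section $\varsigma_j$ of norm at most $p^2$. The map $\varphi^i$ carries $B_J$ to $B_{p^{-i}J}$, which maps to $B/q^{j_0}$. Define
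$$F_{i,j}=\beta(\varphi^i\varsigma_j(y_j)).$$
Clearly $\|F_{i,j}\|\leq p^{Cj}$. By continuity it suffices to prove (\ref{key}) at a generic point $x$, and we may assume that $y\neq0$. There
$$F_{i,j}/P_j-a^ib=\beta\varphi^i(\varsigma_j(y)-y).$$
Lemma \ref{two}(1) gives
\begin{equation}\label{err}
\|\varsigma_j(y)-y\|_r\leq p^{2-cj}\|y\|_J\qquad(r=r_*,\ p^ir_*).
\end{equation}
It remains to bound $\|y\|_J$. Convexity and the relation $\|y\|_{pr}=|a|\,\|y\|_r$ give $\|y\|_J\leq p^{C'\sigma}\|y\|_{r_*}$. Let $j_1\geq j_0$ be minimal with $cj_1>C'\sigma+2$, so that $j_1\leq C\sigma$. By (\ref{err}),
$$\|y\|_{r_*}=\|\varsigma_{j_1}(y)\|_{r_*}\leq p^{Cj_1}/|P_{j_1}|\leq p^{C\sigma+\delta_{j_1}}.$$
Together with (\ref{err}) this proves (\ref{key}) for $j\geq j_1$. If $j<j_1$ then $j\leq C\sigma$, and the left side of (\ref{key}) is trivially at least $-C\sigma-\delta_j$. So (\ref{key}) holds after enlarging $C$.
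\end{proof}

\subsection{Separating Slopes}
Points of $Y$ whose images in $X$ are very close can have only a few different slopes.

\begin{prop}\label{sep}
There is a constant $L_0$ such that, for all $S\geq1$ and $\xi\in X(\cp)$, the function $s$ takes at most $d$ values less than $2S$ on the set $\{x\in Y:\|x-\xi\|<p^{-L_0S}\}$.
\end{prop}
\begin{proof}
The set is open. If the assertion fails, it therefore contains generic points $x_0,\dots,x_d$ with distinct slopes less than $2S$. Write $a_k=a(x_k)$. Regard $y_k=y_{x_k}$ as an element of $D\otimes_{A_0,x_k}\qb$, scaled so that $\|y_k\|_{r_*}=1$. Then $\|y_k\|_{J_0}\leq p^{CS}$. Expanding in a dual basis of the projective module $D$, we can lift $y_k$ to $\tilde y_k\in D\otimes_E\qb$ of norm at most $p^{CS}$.

On $(D/q^j)\otimes_{A_0,x_0}\qb$ the characteristic polynomial of $\nabla$ is $\prod_\alpha\prod_{0\leq m<j}(T-\alpha-m)$. Here $\alpha$ runs over the $d$ eigenvalues of $\Theta$, which are uniformly bounded. For each $\alpha$ remove one factor with $v(\alpha+m)$ maximal, and call the remaining product $Q(T)$. Then $Q(\nabla)$ has rank at most $d$ on this space, and $v(Q(0))\leq dj$ by Lemma \ref{count}.

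Put $z_k=Q(0)^{-1}Q(\nabla)\tilde y_k$. We have $\|z_k\|_{J_0}\leq p^{C(j+S)}$, and $z_k(x_k)=y_k$ since $\nabla y_k=0$. By the rank bound there are scalars with $\max|\lambda_k|=1$ such that $q^j$ divides $\sum\lambda_kz_k(x_0)$. In the coordinates of the free module containing $M$, this sum differs from $y=\sum\lambda_ky_k$ by an element of norm at most $p^{C(j+S)-L_0S}$. With $J'=[p^{-d}r_*,r_*]$, Lemma \ref{two}(1) gives
$$\|y\|_{J'}\leq\max\big(p^{CS-cj},\,p^{C(j+S)-L_0S}\big).$$
Take $j=\lceil C'S\rceil$ with $C'$ large, and then $L_0$ large. We obtain $\|y\|_{J'}<p^{-2dS}$.

Choose $k$ with $|\lambda_k|=1$. The operator $\prod_{m\neq k}(\varphi^{-1}-a_m^{-1})$ has norm at most $p^{2dS}$ from $\|\cdot\|_{J'}$ to $\|\cdot\|_{r_*}$. It sends $y$ to $\lambda_k\prod_{m\neq k}(a_k^{-1}-a_m^{-1})\,y_k$, which has norm at least $1$ because the slopes are distinct. This is a contradiction.
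\end{proof}

\section{Growth at Infinite Slope}
\noindent
Let $\mathcal{W}$ be the open unit disc. Let $Z$ be a smooth rigid curve over $E$ with a finite morphism $(w,a):Z\to\mathcal{W}\times\mathbb{G}_m$, such that $|a|<1$ and $w$ is constant on no component. Keep the notation $s=v(a)$ and $\sigma=s+1$. Both functions are harmonic.

For $t>0$ let $\nu_t$ be the Laplacian of $\min(v(w),t)$. It is the fibre of $w$ over the Gauss point of radius $p^{-t}$, counted with local degrees. Fix a rational $v_0>0$ and put
$$Y=\{v(w)\geq v_0\},\qquad\partial Y=\mathrm{supp}\,\nu_{v_0},\qquad\kappa=\log(1+w)/p.$$
The sets $Y\cap\{s\leq S\}$ are compact. The function $\kappa$ is a finite map from the disc $v(w)\geq v_0$ onto a closed disc $\Delta_0$. For a closed disc $\Delta\subset\Delta_0$ let $Y_\Delta$ be its preimage in $Y$, and let $\partial Y_\Delta$ be the preimage of its Gauss point. Thus $\partial Y_{\Delta_0}=\partial Y$.

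\begin{lem}\label{wmp}
Let $g:Y_\Delta\to[-\infty,\infty)$ be continuous, bounded above, and subharmonic away from $\partial Y_\Delta$. If $g\leq0$ on $\partial Y_\Delta$ then $g\leq0$.
\end{lem}
\begin{proof}
For $\epsilon>0$ the function $g-\epsilon\sigma$ is negative on $\partial Y_\Delta$ and outside a compact set. By the maximum principle it is nowhere positive. Let $\epsilon\to0$.
\end{proof}

Suppose further that $Z$ maps to the generic fibre of $\mathrm{Spf}\,\mathbb{T}$, where $\mathbb{T}$ is a quotient of $\oo[[z_1,\dots,z_r]]$. We say that $Z$ satisfies $(\ddagger)$ if
\begin{enumerate}
\item $\nu_{v_0}(\{s\leq S\})=O(S)$ as $S\to\infty$;
\item every connected component of the $E$-curve $Y$ satisfies $(\dagger)$, and its map to the generic fibre factors through a finite morphism from $X$ to an affinoid $\{\max|z_i|\leq\varrho\}$ with $\varrho<1$.
\end{enumerate}
We assume $(\ddagger)$ for the rest of this section.

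\subsection{A Phragm\'en-Lindel\"of Principle}
Call $g:Y\to[0,\infty)$ \textit{admissible} if it is continuous, vanishes on $\partial Y$, and is subharmonic elsewhere. Lemma \ref{wmp} says that a bounded admissible function is zero. We need this for functions which grow as fast as the slope.

\begin{thm}\label{pl}
An admissible function $g$ with $g=O(\sigma)$ is zero.
\end{thm}

For the proof we may replace $Y$ by one of its connected components over $E$. Take $b$ and $j_0$ from Proposition \ref{approx} with $\p=0$. Call $x\in Y$ \textit{$L$-shallow} if $v(\kappa(x)-m)\leq L\sigma(x)$ for all integers $0\leq m<\sigma(x)^2$.

\begin{lem}\label{step}
For every $L\geq1$ there is $\theta\in(0,1)$ with the following property. If $g$ is admissible, $g\leq\sigma$, and $g=0$ wherever $v(b)>L\sigma$, then $g\leq\theta\sigma$ at all $L$-shallow points.
\end{lem}
\begin{proof}
Put $u=\sigma-g$, which is non-negative and superharmonic. Fix an integer $i\geq4L+4$, and let $c,C$ be the constants of Proposition \ref{approx} for the exponent $-i$. Choose an integer $C_1\geq j_0$ with $cC_1>C+2L$. Put $\epsilon=1/(C_1+1)$ and choose $t_0\geq\dep\Delta_0$ with $p^{-t_0}\leq\epsilon$.

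We claim that there is $C_2\geq1$ as follows. Let $\Delta$ have depth at most $t_0+1$, and suppose that $u\geq\eta\sigma$ on $\partial Y_\Delta$, where $0<\eta\leq1$. Let $x\in Y_\Delta$ satisfy one of the conditions
\begin{enumerate}
\item[(a)] $\dep\kappa(x)\leq\dep\Delta+\epsilon$;
\item[(b)] $\dep\Delta\geq t_0$ and $x$ is $L$-shallow.
\end{enumerate}
Then $u(x)\geq\eta\sigma(x)/C_2$.

By Lemma \ref{wmp} we have $u\geq\eta$ on $Y_\Delta$, so we may assume that $\sigma(x)$ is large. We may also assume that $v(b(x))\leq L\sigma(x)$, since otherwise $u(x)=\sigma(x)$. Put $j=\lceil C_1\sigma(x)\rceil$ and $F=F_{-i,j}$, and let $v_\Delta$ be the value of $v(P_j)$ at the Gauss point of $\Delta$. In both cases $\delta_j(x)\leq L\sigma(x)$, and
$$v(P_j(x))\leq v_\Delta+\epsilon j+\delta_j(x)\leq v_\Delta+(L+1)\sigma(x).$$
Here case (a) is clear and case (b) is Lemma \ref{count}. At $x$ the right side of (\ref{key}) exceeds $L\sigma\geq v(a^{-i}b)$. Hence $v(F)=-is+v(b)+v(P_j)$ at $x$, and so
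$$v_\Delta-v(F(x))\geq is(x)-(2L+1)\sigma(x)\geq\sigma(x).$$
On $\partial Y_\Delta$ we have $\delta_j\leq t_0+1$. There (\ref{key}) gives $v_\Delta-v(F)\leq C_2\sigma\leq C_2u/\eta$, with $C_2$ independent of $j$ and $\Delta$. Now $F$ is bounded, so Lemma \ref{wmp} applies to $v_\Delta-v(F)-C_2u/\eta$. This proves the claim.

Let $x$ be $L$-shallow. Consider the discs $\Delta_0\supset\Delta_1\supset\cdots$ containing $\kappa(x)$ whose depths increase in steps of $\epsilon$. Stop when the depth reaches $t_0$ or when there is no next disc. The number of steps is bounded independently of $x$. We have $u=\sigma$ on $\partial Y$, so case (a) gives $u\geq C_2^{-k}\sigma$ on $\partial Y_{\Delta_k}$. One more application of the claim reaches $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pl}]
Call $g$ \textit{bad} if it is admissible, non-zero and $O(\sigma)$. The following operations preserve badness and do not enlarge $\Omega=\{g>0\}$:
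\begin{enumerate}
\item rescaling, or restricting to a connected component of $\Omega$;
\item passing to $(g-\theta\sigma)^+$, where $0\leq\theta<\sup g/\sigma$;
\item passing to $(g-\epsilon v(F))^+$, where $0\neq F\in A$, $\|F\|\leq1$ and $\epsilon>0$ is small.
\end{enumerate}
After the last of these, $v(F)=O(\sigma)$ on $\Omega$.

Suppose that a bad function exists. We may arrange that $v(b)\leq L\sigma$ on $\Omega$ for some $L\geq1$, and that $\sup g/\sigma=1$. Apply (2) with $\theta$ as in Lemma \ref{step}, and then (1). Now $\Omega$ is connected and has no $L$-shallow point. So it is covered by the open sets
$$U_m=\{v(\kappa-m)>\sigma,\ m<\sigma^2\}\qquad(m\geq0).$$
They are disjoint, because $\sigma^2\leq p^\sigma$. Hence $\Omega\subset U_m$ for one $m$. Apply (3) to a scalar multiple of $\kappa-m$ and rescale so that $\sup g/\sigma=1$. Every point of $\Omega$ is now $L'$-shallow for some $L'\geq L$. Lemma \ref{step} gives $\sup g/\sigma<1$, a contradiction.
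\end{proof}

\subsection{Asymptotic Paths}
Let $f\in\mathbb{T}\otimes_\oo\oo_{\cp}$ vanish on no component of $Z_{\cp}$, and put $h=v(f)\geq0$. An \textit{asymptotic path} for $f$ is a continuous map $\gamma:[0,\infty)\to Y$ along which both $s$ and $h/s$ tend to infinity. It lies in one connected component of $Y$, and we use the notation of \S3 for that component.

\begin{prop}\label{conv}
If $h$ is bounded on $\partial Y$, then the image in $X$ of an asymptotic path converges to a point of $X(\cp)$.
\end{prop}
\begin{proof}
Work on the connected component of $Z_{\cp}$ containing the path. Let $z$ be one of the coordinates $z_i$, and assume that it is not constant there. Suppose that $x\in Y$ and that $z(x)$ is the Gauss point of a disc with centre $c$ and depth $t$. We claim that
\begin{equation}\label{harnack}
h(x)\leq Ct\,\sigma(x).
\end{equation}
The function
$$u=\min\Big(h,\ \frac{h(x)}{t}\min(v(z-c),t)\Big)$$
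is non-negative, superharmonic and piecewise affine. It attains its maximum at $x$. In at least one direction from $x$ it decreases with slope at least $h(x)/t$. So $\mu_u(\{x\})\geq h(x)/t$.

Put $S=2\sigma(x)$ and
$$\Psi=\frac{2}{v_0}\min(v(w),v_0)-1,\qquad\Phi=(S\Psi-s)^+.$$
Then $\Phi$ has compact support contained in $\{s\leq S\}$, and $\Phi(x)\geq S/2$. The difference $\Phi-S\Psi=\max(-S\Psi,-s)$ is subharmonic, so $\mu_\Phi\leq(2S/v_0)\nu_{v_0}$. Proposition \ref{pot}(3) gives
$$\frac{Sh(x)}{2t}\leq\int\Phi\,d\mu_u=\int u\,d\mu_\Phi\leq\frac{2S}{v_0}\int_{s\leq S}h\,d\nu_{v_0}\leq CS^2,$$
which is (\ref{harnack}).

Thus for each $t$ the path $z\circ\gamma$ eventually avoids all Gauss points of depth at most $t$. It is not eventually constant, as $z$ has discrete fibres. So it eventually stays in one open disc of radius $p^{-t}$. Hence every coordinate converges to an element of $\cp$. Since $X$ is finite over a polydisc in these coordinates and the tails of the path are connected, the result follows.
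\end{proof}

\begin{prop}\label{nopath}
The image of an asymptotic path cannot converge to a point $\xi\in X(\cp)$.
\end{prop}
\begin{proof}
Suppose that it does. We work over $\cp$. Let $\mathcal{C}$ be the reduced zero locus of $f$ in the connected component of $X$ containing $\xi$. It contains $\xi$, and it is a curve or a finite set.

\textit{Step 1: distance to $\mathcal{C}$.} There is an integer $e$ as follows. If $K\supset\cp$ is complete and algebraically closed and $x\in X(K)$ is near $\xi$, then some $x^*\in\mathcal{C}(K)$ satisfies
\begin{equation}\label{loj}
\|x-x^*\|^e\leq C|f(x)|.
\end{equation}
Indeed, complete $f$ to a system of parameters at $\xi$. As $X$ is Cohen-Macaulay, this gives a finite flat map, say of degree $e$, from a neighbourhood of $\xi$ to a polydisc. Let $T_k$ be the coordinates on $X$ and $u_k$ indeterminates. The norm of $\sum u_k(T_k-T_k(x))$ vanishes at the image of $x$. So its coefficients are $O(|f(x)|)$ at the point obtained by setting the $f$-coordinate to zero. There it is a product of $e$ linear forms $\sum u_k(T_k(x^*)-T_k(x))$ with $x^*\in\mathcal{C}(K)$. Gauss's lemma gives (\ref{loj}).

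If $\mathcal{C}$ is finite, then for large $S$ all points of the path with $S<s<2S$ lie within $p^{-L_0S}$ of $\xi$. This contradicts Proposition \ref{sep}. So $\mathcal{C}$ is a curve.

\textit{Step 2: the branches.} Choose a function $\tau$ on the normalisation of $\mathcal{C}$ which separates the points above $\xi$ and is \'etale at them. It identifies a neighbourhood of these points with a disjoint union of small closed discs, which we call the branches. Let $\iota$ be the resulting map from the branches to $X$. Write $\tau=\alpha/\beta$ with $\alpha,\beta\in\oo(X)$, where $\beta$ vanishes on no component of $\mathcal{C}$. This extends $\tau$ to a meromorphic function on $X$.

For each branch, apply Proposition \ref{approx} to the prime of $A$ consisting of the functions which vanish on it. We obtain $b$, $P_j$ and $\delta_j$ for that branch, with $b\circ\iota\neq0$. There are infinitely many $j$ such that $\delta_j=O(\log j)$ on every branch where $\kappa$ is constant. Indeed, if $\kappa(\xi)\in\z_p\setminus\z_{\geq0}$, take $j=p^k$ where the coefficient of $p^k$ in the expansion of $\kappa(\xi)$ is non-zero. Otherwise all $j$ will do, because $\kappa(\xi)\neq m$ for $m\geq j_0$.

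Fix an integer $i\geq1$ and a constant $C_1$, both to be specified. Let $j\to\infty$ through the sequence just chosen and put $S=j/C_1$.

\textit{Step 3: a segment of the path.} Call a point of $X(\cp)$ \textit{special} if it is a zero of $P_j$ on a branch where $\kappa$ is not constant. There are finitely many. By Proposition \ref{sep} we can choose $S<S_1<S_2<2S$ with
\begin{equation}\label{gap}
S_2-S_1\geq S/(2d+2),
\end{equation}
such that no point of $Y$ within $p^{-L_0S}$ of $\xi$ has slope in $[S_1,S_2]$, and no point within $p^{-L_0S}$ of a special point has slope $S_1$ or $S_2$. Take a segment of the path on which $S_1\leq s\leq S_2$, with endpoints $x_1,x_2$ of slopes $S_1,S_2$. As $j\to\infty$ the segment tends to $\xi$, and $h/S\to\infty$ uniformly on it.

Let $x$ be on the segment, viewed as a $K$-point, and take $x^*$ as in (\ref{loj}). Then $x^*$ lies on a branch, at distance at least $p^{-L_0S}$ from $\xi$. So $v(\beta(x^*))=O(S)$, while $\|x-x^*\|\leq p^{-h(x)/e+O(1)}$. Comparing $\tau(x)$ with $\tau(x^*)$, we find that $\tau(x)$ lies in the same branch, and that $\bar x=\iota(\tau(x))$ satisfies
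\begin{equation}\label{close}
\|x-\bar x\|\leq p^{-jH_j},\qquad\text{where }H_j\to\infty.
\end{equation}
As $\tau$ is continuous on the segment, a single branch occurs. From now on $b$, $P_j$, $\delta_j$ and $F_{\pm i,j}$ refer to this branch. The branch is a tree, so the segment contains a point $x_0$ such that $\tau(x_0)$ is the least upper bound of $\tau(x_1)$ and $\tau(x_2)$. For every $F\in\oo(X)$ we then have
\begin{equation}\label{top}
v(F(\bar x_k))\geq v(F(\bar x_0))\qquad(k=1,2).
\end{equation}

\textit{Step 4: comparison of slopes.} There is a constant $C_0$, independent of $i$ and $C_1$, such that for large $j$
\begin{equation}\label{small}
v(b)\leq C_0S,\qquad\delta_j\leq C_0S
\end{equation}
at $\bar x_1$ and $\bar x_2$. For $b$ this holds because these points tend to $\xi$ but stay at distance at least $p^{-L_0S}$ from it. If $\kappa$ is constant on the branch, the bound on $\delta_j$ comes from the choice of $j$. Otherwise $\kappa\circ\iota$ is a finite map of discs. Then $v(\kappa\circ\iota-m)$ is at most a constant plus $\sum v(\tau-\tau')$, the sum being over its boundedly many zeros $\tau'$. Each term is at most $L_0S+O(1)$, since we have avoided the special points. By (\ref{top}) the bounds (\ref{small}) also hold at $\bar x_0$. By (\ref{close}) they hold at $x_0,x_1,x_2$.

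Given $i$, choose $C_1$ so large that the right side of (\ref{key}), for the exponents $\pm i$ and any branch, exceeds $(2i+C_0)S$ whenever $s\leq2S$ and $\delta_j\leq C_0S$. Then
$$v(F_{\pm i,j})=\pm is+v(b)+v(P_j)$$
at $x_0,x_1,x_2$. These values are $O(j)$ and $\|F_{\pm i,j}\|\leq p^{O(j)}$. So by (\ref{close}) the functions $F_{\pm i,j}$ have the same valuations at $\bar x_0,\bar x_1,\bar x_2$. Applying (\ref{top}) with both signs gives, for $k=1,2$,
$$i\,|s(x_k)-s(x_0)|\leq v(bP_j)(x_k)-v(bP_j)(x_0).$$
The function $\kappa$ maps the segment into a disc whose depth tends to infinity. By Lemma \ref{count} and (\ref{small}), the right hand side is at most $2C_0S+o(j)$. Hence $S_2-S_1\leq4C_0S/i+o(S)$. If we choose $i>8C_0(d+1)$, this contradicts (\ref{gap}).
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{bdd}
Suppose that $f$ has finitely many zeros on $Y$ and that $h$ is bounded on $\partial Y$. Then $h$ is bounded on $Y\cap\{s\geq S\}$ for large $S$.
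\end{thm}
\begin{proof}
Choose $Q\in\oo_{\cp}[T]$ with $Q(0)\neq0$ such that $Q(a)/f$ is analytic on $Y$. Let $H$ bound $h$ on $\partial Y$. Then $g=(h-v(Q(a))-H)^+$ is admissible and $g\leq h$. Since $v(Q(a))=v(Q(0))$ when $s$ is large, it suffices to show that $g=0$.

Suppose not, and let $\Omega_0$ be a connected component of $\{g>0\}$. If $\Omega_k$ is a connected component of $\{g>k\sigma\}$, then $(g-k\sigma)1_{\Omega_k}$ is admissible and non-zero. By Theorem \ref{pl} it is not $O(\sigma)$, so $\Omega_k$ contains a connected component $\Omega_{k+1}$ of $\{g>(k+1)\sigma\}$. Choose points $x_k\in\Omega_k$ and join $x_k$ to $x_{k+1}$ inside $\Omega_k$. Along the resulting path $g/\sigma\to\infty$. Also $s\to\infty$, because $g$ is bounded on compact sets. So this is an asymptotic path, contrary to Propositions \ref{conv} and \ref{nopath}.
\end{proof}

\section{Zeros on the Eigencurve}

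\subsection{The Halo}
We now write $\e$ for the part of the eigencurve lying over $\bar V$, and we enlarge $E$ when convenient. It is built from $U_p$ and the Hecke operators away from $Np$ (\cite{CM}, \cite{Buz}). We normalise $V_x$ so that geometric Frobenius at $l$ has trace $T_l$. Let $a$ be the eigenvalue of $U_p$. Choose the coordinate $w$ on the weight disc so that weight $k$ and character $\chi$ at $p$ correspond to
$$1+w=\exp(p(k-1))\,\chi(\exp p).$$
The map $(w,a)$ is finite. Let $\mathbb{T}$ be the universal pseudodeformation ring of $\bar V$, with variable determinant (\cite{Che}). The curve $\e$ maps to its generic fibre, $w$ comes from an element of $\mathbb{T}$, and $V\mapsto V^0$ gives a map $R^0\to\mathbb{T}$. We use the following results.

\begin{enumerate}
\item[(E1)] (Coleman \cite{Col}.) A point of weight $(k,\chi)$ and slope less than $k-1$ is classical.
\item[(E2)] (Kisin \cite{Kis}, theorem 6.3; see also \cite{Liu}.) For $x\in\e(\qb)$ the Sen weights of $V_x$ are $0$ and $-\kappa(x)$, and $D_{cris}(V_x)^{\varphi=a(x)}\neq0$.
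\item[(E3)] (The halo theorem of Diao and Yao \cite{DY}, extending Liu, Wan and Xiao \cite{LWX}.) There is $v_1\in(0,1)$ such that, over the annulus $0<v(w)<v_1$, the curve $\e$ is a disjoint union of pieces $\e_n$. These are finite over the annulus, of bounded degree, and $s=\alpha_nv(w)$ on $\e_n$. The $\alpha_n$ are distinct rational numbers lying in finitely many arithmetic progressions.
\item[(E4)] (Newton and Thorne \cite{NT1}, theorem 5.4.) If $V$ belongs to a newform of weight at least 2 without complex multiplication, then $H^1_f(\q,\mathrm{ad}^0V)=0$.
\item[(E5)] (Bellovin \cite{Blv}.) At each characteristic $p$ point of the extended eigencurve of \cite{AIP} and \cite{JN}, the Galois representation $V$ is trianguline. Its parameters are $\delta$ and $\delta^{-1}\det V$, where $\delta$ is unramified and $\delta(p)=a$.
\end{enumerate}

By purity and Poitou-Tate duality, (E4) gives $H^2(G,\mathrm{ad}^0V)=0$ (see \cite{All}). So $R^0[1/p]$ and $\mathbb{T}[1/p]$ are regular at the corresponding points, of dimensions 2 and 3. A classical Eisenstein or CM point of weight $k$ has slope $0$, $(k-1)/2$ or $k-1$. Every non-ordinary component of $\e$ contains classical points with $0<s<(k-1)/2$, and (E4) applies to these. In particular modular components have dimension 3.

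Let $Z$ be the normalisation of a non-empty union of non-ordinary components of $\e$, and let $Z_n\subset Z$ be the preimage of $\e_n$. Fix a character $\chi$ of $p$-power order and $p$-power conductor such that
$$v_0:=v(\chi(\exp p)-1)<v_1.$$
For $k$ in one class modulo $p-1$, the weights $(k,\chi^{\pm1})$ lie in our weight disc, on the circle $v(w)=v_0$. We only use such $k$. If $k-1>\alpha_nv_0$, then a point $x\in Z_n$ of weight $(k,\chi)$ is a classical cusp form. By Atkin-Lehner theory its twist by $\chi^{-1}$ defines a point $x'\in\e$ of weight $(k,\chi^{-1})$ with
$$s(x')=k-1-\alpha_nv_0,\qquad V^0_{x'}\cong V^0_x.$$
We call $x'$ the \textit{twin} of $x$.

\begin{prop}\label{axioms}
$Z$ satisfies $(\ddagger)$.
\end{prop}
\begin{proof}
The first condition follows from (E3). For the second, let $z$ be one of the coordinates $z_i$ of $\mathbb{T}$. For each non-empty $Z_n$ choose $k$ with $0<k-1-\alpha_nv_0\leq p-1$. The twins of the points of $Z_n$ of weight $(k,\chi)$ lie in a fixed affinoid of $\e$. So $v(z)\geq c$ at these points of $Z_n$, with $c>0$ independent of $n$.

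Let $\sum c_mw^m$ be a non-leading coefficient of the characteristic polynomial of $z$ on $Z_n$. It is bounded by 1 on the annulus. Hence on the circle $v(w)=v_0$ its non-constant terms have valuation at least $\min(v_0,v_1-v_0)$. It has valuation at least $c$ at one point of the circle, so its valuation is at least $\min(c,v_0,v_1-v_0)$ on the whole circle. The degrees are bounded, so $v(z)$ has a positive lower bound on $\partial Y$. By Lemma \ref{wmp} the same is true on $Y$. Thus $Y$ maps into an affinoid $\{\max|z_i|\leq\varrho\}$.

Fix a connected component $Y'$ of $Y$. Let $A$ be the normalisation of the image of this affinoid algebra in $\oo(Y')$. Since $Y'$ is normal, $A\subset\oo(Y')$. The reducible locus in $Z$ is discrete and (E2) holds, so it remains to see that $\dim A\leq2$. We know that $\dim A\leq3$. Blow up $X$ so that the strict transform of $\mathcal{M}$ is locally free. Its Sen polynomial descends to the normal ring $A$, and the constant term is zero by (E2). If $\dim A=3$, there is therefore a non-empty open subset of the generic fibre of $\mathrm{Spf}\,\mathbb{T}$ on which $0$ is always a Sen weight. Twisting by characters close to $1$ shows that this is impossible.
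\end{proof}

\begin{thm}\label{zeros}
Let $f\in\mathbb{T}\otimes_\oo\oo_{\cp}$ satisfy $|f|<1$ on $Z$. Assume that
\begin{enumerate}
\item $v(f)$ is bounded on $\partial Y$;
\item for all but finitely many $n$, $|f|\to1$ on $Z_n$ as $|w|\to1$.
\end{enumerate}
Then $f$ has infinitely many zeros on $Z$.
\end{thm}
\begin{proof}
First, infinitely many $Z_n$ are non-empty. Otherwise $s$ is bounded on $\partial Y$, say by $H$. Theorem \ref{pl}, applied to $(s-H)^+$, shows that it is bounded on $Y$ and hence on $Z$. Then $Z$ is finite over $\mathcal{W}$. The norm of $a$ is a unit on $\mathcal{W}$, so its valuation is constant. But this valuation is positive, and it tends to $0$ at the boundary by (E3).

Suppose that $f$ has finitely many zeros, and put $h=v(f)$. For all but finitely many of the non-empty $Z_n$, the norm of $f$ is a unit on the annulus whose absolute value tends to 1 at the boundary. Call these pieces good. On a good piece the norm has valuation $\lambda_nv(w)$ with $\lambda_n\in\z$. We have $\lambda_n\geq1$ because $|f|<1$, and $\lambda_n\leq C$ by (1). In particular $h\leq Cv(w)$ on the good pieces. On each of the others the valuation of the norm is an affine function of $v(w)$ near the boundary, so $h$ is bounded there.

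Together with Theorem \ref{bdd}, this shows that $\{h\geq H\}$ is compact for some $H>Cv_0$. So the Laplacian of $h_1=\min(h,H)$ has finite total mass $m_0$. For $\epsilon>0$ and $0<t<v_0$ put
$$u=(h_1-\epsilon s)^+,\qquad\Psi=\min(v(w),v_0)-\min(v(w),t).$$
Their supports have compact intersection. Also $\mu_u\leq\mu_{h_1}$, because $u-h_1=\max(-h_1,-\epsilon s)$ is subharmonic. Therefore
$$\int u\,d\nu_{v_0}-\int u\,d\nu_t=\int\Psi\,d\mu_u\leq v_0m_0.$$
On a good piece $u\leq(C-\epsilon\alpha_n)^+v(w)$. So the contribution of the good pieces to $\int u\,d\nu_t$ tends to zero with $t$. The other pieces contribute at most $H$ times their total degree. Hence $\int u\,d\nu_{v_0}$ is bounded independently of $\epsilon$, and so $\int h_1\,d\nu_{v_0}<\infty$. But each of the infinitely many good pieces contributes $\lambda_nv_0\geq v_0$ to this integral.
\end{proof}

\begin{proof}[Proof of Theorem C]
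Let $Z$ be the normalisation of the component and let $w_0\in\mathcal{W}(\cp)$. Both hypotheses of Theorem \ref{zeros} are clear for $f=w-w_0$.
\end{proof}

\subsection{The Picard Theorem}
Let $y$ be a characteristic $p$ point of the extended eigencurve with $|a(y)|<1$. Its residue field is a local field of characteristic $p$. The representation $V_y^0$ defines a map from $R^0$ to its ring of integers, whose kernel we call $\mathfrak{q}_y$.

\begin{lem}\label{ends}
The ratio $v(a(y))/v(w(y))$ is determined by $\mathfrak{q}_y$.
\end{lem}
\begin{proof}
In characteristic $p$ the group $\Gamma$ has no finite orbit on an annulus, so a coherent sheaf with an action of $\Gamma$ is locally free. Hence $(\varphi,\Gamma)$-modules form an abelian category in which the objects of rank one are simple. It follows that the unordered pair of parameters of a trianguline representation depends only on its semisimplification.

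Suppose that $y$ and $y'$ take values in a common local field and induce the same map on $R^0$. By (E5) the characters $\delta^2/\det V$ at $y$ and $y'$ are equal or inverse to each other. Evaluating at $p$ gives $v(a(y))=v(a(y'))$. Evaluating at $\exp p$ gives $v(w(y))=v(w(y'))$.

If $\mathfrak{q}_y$ were maximal, we could take for $y'$ the composite of $y$ with the $|\f|$-th power map. This is impossible since $v(a(y))>0$. So the residue field of $y$ is a finite extension of the local field $\Frac(R^0/\mathfrak{q}_y)$. Two points with the same kernel can therefore be placed in a common local field as above.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $Z$ be the normalisation of $\e_R$. Lift $f$ to $R^0$, map it to $\mathbb{T}$, and suppose that $f-c$ has only $m$ zeros on $Z$. We verify the hypotheses of Theorem \ref{zeros} for $f-c$, which gives a contradiction.

Let $\alpha_n$ be large, and consider the $m+1$ smallest allowed $k$ with $k-1>\alpha_nv_0$. The mutual distances of the weights $(k,\chi^{-1})$ are at least some $\epsilon>0$ independent of $n$. So we can choose $k$ such that $(k,\chi^{-1})$ is at distance at least $\epsilon$ from the weights of all the zeros. Let $x\in Z_n$ have weight $(k,\chi)$. Its slope is strictly between $(k-1)/2$ and $k-1$, so (E4) applies and $\Spec R$ is the only component through $V_x^0$. The twin $x'$ has positive slope, so it lies on $\e_R$. As $n$ varies, the twins stay in a fixed compact set on which $f-c$ has no zero. Since $f(x)=f(x')$, the valuation of $f-c$ at the points $x$ is bounded independently of $n$. The norm of $f-c$ from $Z_n$ is a unit, so its valuation is constant on the circle $v(w)=v_0$. This proves (1).

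For (2), let $\alpha_n>0$. Consider the affinoid $\{|p|^{v_0}\leq|w|,\ |a|=|w|^{\alpha_n}\}$ of the extended eigencurve, and the closed subspace $U_n$ cut out by the kernel of $R^0\to R$. It contains the image of $Z_n\cap\{v(w)\leq v_0\}$. The ring $R/(p,f)$ has finitely many primes. By Lemma \ref{ends}, for all but finitely many $n$ the function $f$ vanishes at no characteristic $p$ point of $U_n$. Then $fg+pg'=1$ for functions $g,g'$ on $U_n$. These are bounded by a negative power of $|w|$, which is the absolute value of a topologically nilpotent unit. So $|f|\to1$, and hence $|f-c|\to1$, as $|w|\to1$.
\end{proof}

\begin{lem}\label{fibres}
The map $x\mapsto V_x^0$ has finite fibres on $\e(\qb)$.
\end{lem}
\begin{proof}
Fix $V^0$ and write $V_x=V^0\otimes\eta$. Let $\delta$ be the unramified character with $\delta(p)=a(x)$. By (E2), $D_{rig}^\dagger(V^0)[1/t]$ has a submodule of rank one with parameter $\delta\eta^{-1}$. This leaves at most two possibilities for $\delta\eta^{-1}$ up to algebraic characters. Its Sen weight is one of the two Sen weights of $V^0$, so there are finitely many possibilities in all. By class field theory, the restriction of $\eta$ to inertia at $p$ determines $\eta$ up to finitely many choices. So there are finitely many pairs $(w(x),a(x))$.
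\end{proof}

\begin{proof}[Proof of the Corollary]
The curve is cut out by a prime element $f$ of $R$ which does not divide $p$. Apply Theorem A and Lemma \ref{fibres}.
\end{proof}

\subsection{Failure Points}
For $l\nmid Np$ put
$$f_l=l\,\mathrm{tr}(\Fr_l)^2-(l+1)^2\vartheta(\Fr_l)\in R^0.$$
It vanishes at $x$ exactly when the eigenvalues of $\Fr_l$ on $V_x$ have ratio $l^{\pm1}$, that is, when $\pi(\rho_{x,l},N_x)$ is one dimensional. It lies in the maximal ideal when $l$ is a level raising prime.

Only finitely many zeros of $f_l$ on $\e$ have $V_x$ reducible. Indeed, if $V_x^0=\eta\oplus\vartheta\eta^{-1}$ is such a zero, there are finitely many possibilities for $\eta(\Fr_l)$. The element $\Fr_l$ generates an open subgroup of the maximal abelian pro-$p$ quotient of $G$. So there are finitely many $\eta$, and Lemma \ref{fibres} applies. Consequently, if $l$ is a level raising prime and $f_l$ is prime to $p$ in $R$, then Theorem A gives infinitely many failure points on $\e_R$.

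\begin{proof}[Proof of Theorem B]
(1) Take $N=1$ and $\bar V=1\oplus\omega^{-1}$, where $\omega$ is the mod $p$ cyclotomic character. Every $l\neq p$ is a level raising prime. The critical Eisenstein series of weight $p+1$ is a non-ordinary point of $\e$, so a modular component exists.

By \cite{Bel}, the tangent space of $R^0\otimes_\oo\f$ has dimension at most
$$h^1(G,\f)+h^1(G,\omega)\,h^1(G,\omega^{-1}).$$
We have $h^1(G,\f)=1$, and $h^1(G,\omega)=1$ by Kummer theory. If $p=3$ then $\omega^{-1}=\omega$. If $p\geq5$, then $p$ does not divide the numerator of $B_2$, so by Herbrand's theorem $H^1(G,\omega^{-1})$ injects into the one dimensional space $H^1(\qp,\omega^{-1})$. Thus $R^0$ is a quotient of $\oo[[X,Y]]$. It has a component of dimension 3, so $R^0=R=\oo[[X,Y]]$.

It remains to see that $f_l$ is non-zero in $\f[[X,Y]]$. Let $\eta:G\to\f[[T]]^\times$ be the universal character of the cyclotomic $\z_p$-extension. On the deformation $\eta\oplus\omega^{-1}\eta^{-1}$ the ratio of the eigenvalues of $\Fr_l$ does not lie in $\f$. So $f_l$ does not vanish there.

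(2) Let $\p$ be one of the finitely many minimal primes over $pR$, so that $\dim R/\p=2$. We show that the primes $l$ with $f_l\in\p$ have density zero. Let $\rho$ be the semisimple representation of $G$ over an algebraic closure of $\Frac(R/\p)$, and let $H$ be the Zariski closure of its image. The identity component $H^\circ$ is trivial, a torus, or $SL_2$.

In the first case $R/\p$ is finite. In the second, $\rho$ is a sum of two characters or is induced from a quadratic field. Since $\det\rho$ has finite order, class field theory shows that the characters involved factor through a group of $\z_p$-rank at most one. Then $\dim R/\p\leq1$. Hence $H^\circ=SL_2$.

The condition $\mathrm{tr}^2/\det\in\f_p$ therefore defines a nowhere dense subvariety of $H$. Its preimage in $G$ is closed, and it has Haar measure zero. To see this, take an irreducible subvariety of $H$ of least dimension whose preimage has positive measure. Its distinct translates under $\rho(G)$ meet in measure zero, so they are finite in number. Hence it is stable under $H^\circ$ and is a component of $H$. If $f_l\in\p$ then $\Fr_l$ lies in this closed set of measure zero, and the Chebotarev density theorem completes the proof.
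\end{proof}

\end{document}
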